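\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{conv}[thrm]{Convention}
\newcommand{\eps}{\varepsilon}
\newcommand{\GG}{\mathbb G}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathsf E}
\newcommand{\HH}{\mathsf H}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\zz}{\mathsf z}
\newcommand{\uu}{\mathsf u}
\newcommand{\vol}{\,\mathrm{vol}}
\newcommand{\av}{\operatorname{av}}

\begin{document}

\begin{abstract}
The solutions of the quaternionic contact (qc) Yamabe equation on a compact qc manifold of
dimension at most $27$ are shown to form a compact set, unless the manifold is the standard
sphere. In dimensions $7$, $15$ and $23$ the horizontal distribution is assumed to be spin.
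The estimates are locally uniform in the qc structure, and in this form they fail in every
dimension $4n+3\geq 31$.
\end{abstract}

\title[Compactness for the qc Yamabe problem]{Compactness for the quaternionic contact
Yamabe problem and its critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The boundaries of the real, complex and quaternionic hyperbolic spaces are the models of
conformal, CR and quaternionic contact (qc) geometry. The last of these was introduced by
Biquard \cite{Biq1}. A qc structure on $M^{4n+3}$ is a distribution $H$ of corank three, given
locally by a form $\eta=(\eta_1,\eta_2,\eta_3)$ such that the $d\eta_i|_H$ are the fundamental
forms of a quaternionic Hermitian structure. Put
\[
N=2n+2,\qquad s=\frac{Scal}{8n(n+2)},\qquad L=-\frac1{nN}\triangle+s,
\]
where $Scal$ is the qc scalar curvature and $\triangle$ is the sub-Laplacian. The homogeneous
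dimension is $2N+2$, and $s(u^{2/N}\eta)=u^{-1-2/N}Lu$. When the qc Yamabe constant is positive,
the qc Yamabe problem amounts to the equation
\begin{equation}\label{Y}
Lu=2u^{1+2/N},\qquad u>0 .
\end{equation}
Wang \cite{Wei} found a solution when the Yamabe constant is smaller than that of the sphere.
Ivanov and Petkov \cite{IP} verified this inequality whenever the qc conformal curvature $W^{qc}$
of \cite{IV} is not identically zero. The solutions on the sphere were determined in \cite{IMV4};
they form a non-compact family.

The aim of this paper is to control \emph{all} solutions of \eqref{Y}, with no assumption on
their energy. Our main result is the following.

\begin{thrm}\label{main}
Let $(M,\eta)$ be a compact connected qc manifold of dimension $4n+3\leq27$ with positive qc
Yamabe constant. Let $\eta^{(k)}$ be qc structures converging to $\eta$ in $C^\infty$, and let
$u_k$ solve \eqref{Y} for $\eta^{(k)}$.
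\begin{enumerate}[a)]
\item If $p_k\to p$ and $u_k(p_k)\to\infty$, then $W^{qc}$ and its horizontal covariant
derivatives of order at most $2n$ vanish at $p$.
\item If $H$ is spin and $(M,\eta)$ is not qc equivalent to the standard sphere, then $u_k$ and
$1/u_k$ are bounded in $C^\infty(M)$. In particular, the set of solutions of \eqref{Y} is compact.
\end{enumerate}
\end{thrm}

The spin condition is automatic if $n$ is even, and also if $\eta$ is globally defined. By a),
it can be dropped if $W^{qc}$ vanishes to order $2n$ at no point. The dimension bound is optimal.

\begin{thrm}\label{sharp}
For every $n\geq7$ there are qc structures $\eta^{(k)}\to\eta$ on $S^{4n+3}$, arbitrarily close
to the standard one, and solutions $u_k$ of \eqref{Y} for $\eta^{(k)}$, such that
$\max u_k\to\infty$ and $\eta$ is not locally spherical.
\end{thrm}

The structure in Theorem~\ref{sharp} varies with $k$. We do not construct a single structure
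with a non-compact set of solutions.

In Riemannian geometry compactness was conjectured by Schoen \cite{Sch}. Khuri, Marques and
Schoen \cite{KMS} proved it for spin manifolds of dimension at most $24$, and Brendle and Marques
\cite{Br,BM} disproved it in higher dimensions. In CR geometry it is known in dimensions three
and five when the mass is positive \cite{Af,APH}, and under non-vanishing conditions on the
$2$-jet of the Chern tensor \cite{ATWZ}. The last paper also contains counterexamples in high
dimensions. We know of no earlier compactness theorem for general qc manifolds.

We follow Schoen's strategy, in which a Pohozaev identity is compared with a positive mass
theorem. The main difficulty is the sign of a quadratic form on the Taylor coefficients of the
structure. The expansion in \cite{IP} concerns the first coefficient, $W^{qc}(p)$, whereas we need
all coefficients of weight at most $N$. The key idea is to regard them as singular deformations
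of the sphere. These deformations form a ladder representation of $Sp(n+1,1)$, on which we
diagonalize the second variation of the total scalar curvature (Section~\ref{second}). The
quadratic form then becomes a sum of expressions $\sum_iw_iP(i)P(i+1)$ with $P$ a polynomial.
Hahn polynomials show that it is positive exactly when $n\leq6$ (Section~\ref{explicit}).

The positive mass theorem that we need is proved in Section~\ref{normal}; for the mass of
spherical qc manifolds see \cite{SW}. We use Witten's method \cite{Wit} on the part of the spinor
bundle where the vertical derivatives drop out, as Cheng and Chiu \cite{CC} did for CR
$5$-manifolds. The harmonic spinors are obtained from Biquard's twistor space.

\begin{conv}\hfill
\begin{enumerate}[a)]
\item In dimension seven a qc structure is required to have Reeb vector fields \cite{D}.
\item $K=Sp(n+1)Sp(1)$ and $K_0=Sp(n)Sp(1)$. The standard complex modules of $Sp(n)$ and $Sp(1)$
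are $\EE$ and $\HH$, so that $H_{\CC}=\EE\otimes\HH$. We identify $H$ with $H^*$.
\item For $\mathbb R^3$-valued forms, $(a\times b)_i=\sum\epsilon_{ijk}a_j\wedge b_k$ and
$a_e=\sum e_ia_i$. We put $*\eta=\frac12\eta\times\eta$ and
$\eta_{123}=\eta_1\wedge\eta_2\wedge\eta_3$, and we often omit wedge signs.
\item $(a)_i=a(a+1)\cdots(a+i-1)$. An estimate $O(\rho^a)$ includes the corresponding
scale-invariant estimates for derivatives.
\end{enumerate}
\end{conv}

\section{Quaternionic contact manifolds}

\subsection{The structure equation and its linearization}
Let $\theta$ be an adapted orthonormal coframe of $H$ which vanishes on the Reeb fields $\xi_i$.
The fundamental forms $\omega_i=g(I_i\cdot,\cdot)$ have constant coefficients in $\theta$. Let
$\alpha$ be the $sp(1)$-part of the Biquard connection $\nabla$, and put
$A=\alpha+\frac s2\eta$. By \cite[Proposition~3.1]{IV1},
\begin{equation}\label{str}
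d\eta+A\times\eta=\Omega,\qquad \Omega_i=2\omega_i .
\end{equation}
Conversely, every coframe satisfying \eqref{str} defines a qc structure. Let
$F=dA+\frac12A\times A$. By the formula for the Ricci $2$-forms \cite{IMV,IV1}, the component of
$F|_H$ along $\Omega$ is $-\frac s2\Omega$. We use the volume form
$\mathrm{vol}=\eta_{123}\Omega_1^{2n}$.

The horizontal curvature of $\nabla$ is a linear combination of $s$, the two torsion tensors,
which lie in $S^2\EE\otimes S^2\HH$ and $\Lambda^2_0\EE$, and $W^{qc}\in S^4\EE$. The structure
is locally spherical if and only if $W^{qc}=0$. It is locally isomorphic to the flat model if the
horizontal curvature vanishes. See \cite{IMV,IV,MS}.

A \emph{deformation} is a solution $(\dot\theta,\dot\eta,\dot A)$ of the linearization of
\eqref{str}. If $\dot\eta=0$, the vertical, mixed and horizontal parts of
$\dot A\times\eta=\dot\Omega$ show that $\dot A=0$ and that $\dot\theta$ is an $sp(n)$-rotation.
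So we may specify a deformation by $\dot\eta$. Equation \eqref{str} is a conformally invariant
condition on the $1$-jet of $\eta$. Hence $\dot\eta\mapsto u\dot\eta$ identifies the deformations
of $\eta$ with those of $u\eta$. A deformation is \emph{trivial} if it is generated by a vector
field, a rotation of the coframe and a conformal change.

\subsection{The flat model and the sphere}
Let $(\GG,\eta_0)$ be the quaternionic Heisenberg group, with coordinates $(x,t)$, gauge
$\rho=(|x|^4+|t|^2)^{1/4}$ and dilations $\delta_\eps$ generated by the vector field $Z$. The
fundamental solution of $L$ is a positive multiple of $\rho^{-2N}$. Put
\[
U=\big((1+|x|^2)^2+|t|^2\big)^{-N/2},\qquad U_\eps=\eps^{-N}U\circ\delta_{1/\eps}.
\]
We scale $\eta_0$ so that $\eta_S=U^{2/N}\eta_0$ is the Cayley transform of the unit 3-Sasakian
sphere. In the 3-Sasakian frame $s=2$, $A=-\eta$ and $F=-\Omega-*\eta$. The kernel of
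$\triangle_S+4n$ on the sphere consists of the linear functions \cite{IMV2}. One of them is
$f=2+\frac2NZU/U$. It satisfies $\mathcal L_Z\eta_S=f\eta_S$ and $f(\infty)=-2$.

\begin{thrm}[{\cite[Theorem~1.1]{LS}; see also \cite[Corollary~1.2]{IMV4}}]\label{Liou}
Every smooth positive solution of \eqref{Y} on $\GG$ is a left translate of some $U_\eps$.
\end{thrm}

We use freely the maximum principle, the Harnack inequality, the interior estimates and the Green
function bounds for sub-Laplacians \cite{Bo,RS,SC}. They are uniform on $C^\infty$-compact
families of structures.

\subsection{The twistor space}\label{twistor}
We recall the construction of \cite{Biq1,D} in a convenient form. For a null vector
$\zeta\in\CC^3\setminus0$ let
\[
\mathcal D_\zeta=\{X\in T_\CC M:\ \eta(X)\in\CC\zeta,\ X\lrcorner\,\Omega_\zeta=0\}.
\]
On the bundle of null vectors consider $\lambda=\zeta\cdot\eta$. By \eqref{str}, the form
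$d\lambda=\sum(d\zeta+A\times\zeta)_i\wedge\eta_i+\Omega_\zeta$ has constant rank, so its kernel
is involutive. This kernel defines a CR structure on the bundle $\mathcal Z\to M$ of null lines.
The space $T^{0,1}\mathcal Z$ is spanned by the horizontal lift of $\mathcal D_\zeta$ and the
antiholomorphic tangents to the fibres $\mathbb{CP}^1$. Functions of degree one in $\zeta$ are
sections of a CR line bundle $\OO(2)$, and on a fibre
\begin{equation}\label{Dstar}
\mathcal D^*=\EE\otimes\OO(1)\ \oplus\ \OO(2).
\end{equation}
A deformation preserves the rank of $d\lambda$ to first order. Therefore
$\beta=\zeta\cdot\dot\eta|_{T^{0,1}\mathcal Z}$ is a $\bar\partial$-closed form with values in
$\OO(2)$.

On $\GG$ each $\mathcal D_\zeta$ is a subalgebra of the complexified Lie algebra. In each weight,
the forms in $\Lambda^\bullet\mathcal D^*_\zeta$ with polynomial coefficients make up a complex of
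holomorphic vector bundles on $\mathbb{CP}^1$. By the Poincar\'e lemma along the cosets of the
unipotent group $\exp\mathcal D_\zeta$, it resolves the bundle $\mathcal P$ of polynomials on the
coset space. Hence, for forms with polynomial coefficients,
\begin{equation}\label{poly}
H^q(\mathcal Z,\OO(k))=H^q(\mathbb{CP}^1,\mathcal P\otimes\OO(k)),\qquad
\text{which vanishes for } q\geq2 .
\end{equation}
The annihilator of $\mathcal D_\zeta$ is $(\EE\oplus\HH)\otimes\OO(-1)$. So $\mathcal P$ has a
filtration with quotients $S^a\EE\otimes S^b\HH\otimes\OO(-a-b)$.

\begin{lemma}\label{coh}
\begin{enumerate}[a)]
\item If $\beta$ is exact, the deformation is trivial.
\item A $K_0$-invariant polynomial deformation of $\GG$ is trivial.
\item Modulo trivial ones, the $K$-finite deformations of the sphere embed in
$\bigoplus_{k\geq0}\mathcal F_k$, where $\mathcal F_k=S^{k+4}\CC^{2n+2}\otimes S^k\CC^2$
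(compare \cite{LeB,Biq2}).
\end{enumerate}
\end{lemma}
\begin{proof}
a) Since $\beta$ vanishes on the fibres, a primitive is holomorphic on them. So it equals
$\zeta\cdot\eta(Y)$ for a vector field $Y$. Subtracting the deformation generated by $Y$, we may
assume $\beta=0$. Then the vertical part of $\dot\eta$ lies in $co(3)$. Its horizontal part lies
in the kernel of $\EE\otimes\HH\otimes S^2\HH\to\EE\otimes S^3\HH$, so it equals
$X\lrcorner\,\Omega$ with $X$ horizontal.

b) A quotient with $a>0$ contains no $Sp(n)$-invariants. A quotient with $a=0$ contributes
$S^b\HH\otimes S^{b-4}\HH$ to $H^1(\mathcal P\otimes\OO(2))$, and this contains no
$Sp(1)$-invariants.

c) For the sphere, $\mathcal Z=\{|\zz|=|\uu|\}\subset\mathbb P(\CC^{2n+2}\oplus\CC^2)$ is a circle
bundle over $\mathbb{CP}^{2n+1}\times\mathbb{CP}^1$. By Fourier expansion, the $K$-finite part of
$H^1(\mathcal Z,\OO(2))$ is $\bigoplus_pH^1(\OO(p,2-p))$. Apply the K\"unneth formula.
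\end{proof}

\section{QC normal coordinates and the mass}\label{normal}

\subsection{The normal form}
A triple $(\dot\theta,\dot\eta,\dot A)$ on $\GG$ has \emph{weight} $j$ if its members are
homogeneous of orders $j+1$, $j+2$ and $j$. In the space of polynomial deformations of weight
$j\geq1$, fix a $K_0$-invariant complement $\mathcal H_j$ of the trivial ones. By
Lemma~\ref{coh}~b),
\begin{equation}\label{noinv}
\text{every $K_0$-invariant linear functional on $\mathcal H_j$ is zero.}
\end{equation}

\begin{lemma}\label{nf}
Near any $p\in M$ there are a conformal factor, equal to $1$ and critical at $p$, coordinates
centred at $p$, and an adapted coframe, such that $(\theta,\eta,A)$ is the flat triple plus
\[
\sum_{j=1}^{2N}\big(h_j+P_j(h_1,\dots,h_{j-1})\big)+(\text{terms of weight}>2N),
\qquad h_j\in\mathcal H_j .
\]
Here $P_j$ is a universal polynomial of weight $j$ without linear terms. The construction is
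$K_0$-equivariant and depends smoothly on the structure and on the frame at $p$.
\end{lemma}
\begin{proof}
In exponential coordinates of an adapted frame, the triple is the flat one plus terms $e_j$ of
weights $j\geq1$. Fix an invariant complement of the deformations among all triples of weight $j$.
By \eqref{str}, the component of $e_j$ in this complement is a quadratic polynomial in
$e_1,\dots,e_{j-1}$. A change of coordinates, frame and scale of weight $j$ adds an arbitrary
trivial deformation to $e_j$ and preserves the lower terms. We proceed by induction on $j$. At the
steps $j=1,2$ we may add infinitesimal automorphisms of $\GG$. Their conformal factors span the
linear functions of $x$ and of $t$, and we use them to make the conformal factor critical at $p$.
\end{proof}

Suppose that $h_1=\dots=h_N=0$. Then $W^{qc}=O(\rho^{N-1})$. Let $LG=0$ on a punctured ball, with
$\rho^{2N}G\to1$ at the origin. Since $L\rho^{-2N}=O(\rho^{-N-1})$, the Green function bounds give
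\begin{equation}\label{G}
G=\rho^{-2N}(1+z),\qquad z=O(\rho^{N+1}).
\end{equation}
Denote the average over $K_0$ by a bar. When we average the equation, the terms linear in the
$h_j$ disappear by \eqref{noinv}. So the flat sub-Laplacian of $\bar G$ is $O(\rho^{-1})$, and
\begin{equation}\label{mass}
\bar z=m\rho^{2N}+O(\rho^{2N+1/2})
\end{equation}
for a constant $m=m(G)$, which we call the \emph{mass} of $G$.

\subsection{A positive mass theorem}
\begin{thrm}\label{pmt}
Let $M$ be compact and connected, of any dimension, with $L>0$ and $H$ spin. Suppose that
$h_1=\dots=h_N=0$ at $p$, and let $G$ be the Green function with pole $p$, normalized as in
\eqref{G}. Then $m(G)>0$, unless $M$ is qc equivalent to the standard sphere.
\end{thrm}
\begin{proof}
We work on $M\setminus p$ with $\hat\eta=G^{2/N}\eta$, for which $s=0$. The inversion identifies
$\rho^{-4}\eta_0$ with $\eta_0$. So the end of $M\setminus p$ is the exterior of a ball in $\GG$,
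with gauge $R=1/\rho$, and the coframe is flat up to $O(R^{-N-1})$.

\emph{Step 1. The Weitzenb\"ock formula.} The spinor bundle of $H$ is the sum of the bundles
$\Sigma_r=\Lambda_0^{n-r}\EE\otimes S^r\HH$, and the horizontal Dirac operator $D$ maps $\Sigma_0$
to $\Sigma_1$ (see \cite{KSW}). In the Lichnerowicz formula, $\nabla_{\xi_i}$ is multiplied by the
Clifford action of $\omega_i$, which is zero on $\Sigma_0$. The module
$\operatorname{End}\Sigma_0$ is the sum of the $Sp(n)$-modules with highest weights
$(2,\dots,2,0,\dots,0)$. So neither the torsion nor $W^{qc}$ acts, and on $\Sigma_0$
\begin{equation}\label{weitz}
D^*D=\nabla^*\nabla+c_0s .
\end{equation}
Taking the trace, we see that $c_0s$ is a positive multiple of the scalar contraction of the
$sp(n)$-part of the curvature. This contraction is $Scal-12ns=4n(2n+1)s$, so $c_0>0$.

The equation $\nabla^*\nabla\phi=O(R^{1-N})$ has a solution $\phi=O(R^{3-N})$. Indeed, let $Lb$ be
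positive on $M$ and equal to $\rho^{-N-5}$ near $p$. Then $b/G=O(R^{3-N})$. By Kato's inequality,
a multiple of $b/G$ bounds the solutions of the Dirichlet problems on an exhaustion.

\emph{Step 2. For every constant $\varphi_0\in\Sigma_0$ there is
$\varphi=\varphi_0+O(R^{-N-1})$ with $D\varphi=0$.} The spin condition says that $n$ is even or
that $\HH$ is globally defined. Thus $\OO(-n-2)$ exists on $\mathcal Z$. By \eqref{Dstar},
\[
\Lambda^q\mathcal D^*\otimes\OO(-n-2)=\Lambda^q\EE\otimes\OO(q-n-2)\ \oplus\
\Lambda^{q-1}\EE\otimes\OO(q-n-1).
\]
Let $\mathcal R^0_q$ and $\mathcal R^1_q$ be the cohomology bundles of this bundle along the
fibres. Their sections form the first page of the Leray spectral sequence of $\bar\partial$. We
have $\mathcal R^0_q=0$ for $q\leq n$. Let $\epsilon$ be the symplectic form of $\EE$. By
\eqref{str}, the differentials that we need are, up to non-zero constants in each term,
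\begin{align*}
d_1&:\mathcal R^1_{n-1}=(\Lambda^{n-1}\EE\otimes\HH)\oplus\Lambda^{n-2}\EE\to
\mathcal R^1_n=\Lambda^n\EE, &(a,a')&\mapsto\nabla\wedge a+\epsilon\wedge a',\\
d_1&:\mathcal R^0_{n+1}=\Lambda^n\EE\to
\mathcal R^0_{n+2}=\Lambda^{n+2}\EE\oplus(\Lambda^{n+1}\EE\otimes\HH),
&\varphi&\mapsto(\epsilon\wedge\varphi,\nabla\wedge\varphi).
\end{align*}
The kernel of the second map consists of the sections of $\Sigma_0$ with $D\varphi=0$. For
$a\in\Sigma_1$, the primitive part of $\nabla\wedge a$ is a non-zero multiple of $D^*a$.

The differential $d_2$ maps the kernel of the first map to the kernel of the second. To compute it,
take the fibrewise harmonic representative, correct it by the fibrewise Green operator applied to
its $\bar\partial$, and apply $\bar\partial$. So $d_2$ is a differential operator whose
coefficients are universal smooth functions of a jet of the coframe. Under constant rescaling it
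has weight $3$ in $a$ and weight $2$ in $a'$.

On $\GG$, \eqref{poly} with $q=n+1$ shows that $\varphi_0=d_2(a_0,a_0')$ for homogeneous
polynomials of orders $3$ and $2$ with $d_1(a_0,a'_0)=0$. Transplant them to the end of
$M\setminus p$ and cut them off. Then $d_1(a_0,a_0')=O(R^{1-N})$. By Step 1 we can remove the
primitive part of this error by adding $D\phi=O(R^{2-N})$ to $a_0$. The rest is removed by adding
a term $O(R^{1-N})$ to $a_0'$. Applying $d_2$ gives $\varphi$.

\emph{Step 3. The boundary term.} Integrate \eqref{weitz} and sum over an orthonormal basis of
spinors $\varphi_0$. In the boundary integral at radius $R$ the quadratic errors are $O(R^{-2})$.
The term linear in $\varphi-\varphi_0$ vanishes. To see this, cut $\varphi-\varphi_0$ off near the
origin of $\GG$ and use the flat formula \eqref{weitz}. What remains is a $K_0$-invariant linear
functional of the perturbation of the coframe. By \eqref{noinv} and \eqref{mass}, only the
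conformal perturbation $mR^{-2N}$ contributes to the limit. Cut it off near the origin of $\GG$
and linearize \eqref{weitz}. Its contribution is then $c_0\int\dot s\,|\varphi_0|^2\vol$, a
positive multiple of $m$. Hence
\[
\sum\int|\nabla\varphi|^2\vol=cm,\qquad c>0 .
\]

\emph{Step 4. Rigidity.} If $m\leq0$, then $\Sigma_0$ has a horizontally parallel orthonormal
frame. By the Ricci identity the $sp(n)\otimes sp(n)$-part of the curvature vanishes, so
$W^{qc}=0$. In a flat chart write $\hat\eta=e^{2v}\eta_0$. The two connections on $\Sigma_0$
differ by an invariant Hermitian endomorphism of $H\otimes\Sigma_0$ applied to $dv\otimes\varphi$.
This endomorphism is trace-free, and it is non-zero because $c\neq0$. Since $H\otimes\Sigma_0$ has
two irreducible summands, its eigenvalue $\gamma$ on the Cartan product is non-zero.

The Cartan component of the flat derivative of $e^{\gamma v}\varphi$ therefore vanishes. This is a
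first BGG equation, and its solutions on $\GG$ are polynomials \cite{CSS}. So $e^{2\gamma v}$ is a
polynomial in every flat chart. In the inverse of a flat chart centred at $p$ it is bounded, hence
constant. The torsion of $\hat\eta$ is real analytic and vanishes near $p$, so it vanishes
identically. Thus $\hat\eta$ is complete and flat, and its universal cover is $\GG$. The end of
$M\setminus p$ is simply connected and $\GG$ has only one end, so the covering is trivial. Near $p$
the resulting isomorphism is an isometry between exterior domains of $\GG$. It therefore extends
to a qc equivalence of $M$ with the sphere.
\end{proof}

\section{The second variation of the qc Yamabe functional}\label{second}

\subsection{A polynomial extension of the functional}
For an \emph{arbitrary} pair $\mathbf c=(\eta,A)$ put $\Omega=d\eta+A\times\eta$ and
\[
\Phi(\mathbf c)=\int\av\Big(-2\eta_{123}F_e\Omega_e^{2n-1}+\frac{\eta_e\Omega_e^{2n+1}}{2n+1}
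-\frac{2N}{N+1}\eta_{123}\Omega_e^{2n}\Big),
\]
where $\av$ is the average over unit vectors $e\in\mathbb R^3$. The functional is invariant under
diffeomorphisms and $SO(3)$ gauge transformations. On a qc structure it equals
$\int(s-\frac{2N}{N+1})\vol$.

\begin{lemma}\label{first}
At a qc structure, $d\Phi(\eta',A')=\int\Lambda(F+\Omega+*\eta,\eta')$, where
\begin{equation}\label{Lam}
\Lambda(T,\eta')=\av\Big(2n\,\eta_e\eta'_e(T\times\eta)_e\Omega_e^{2n-1}
-2(\eta'\cdot*\eta)T_e\Omega_e^{2n-1}-2(2n-1)(\Omega\cdot*\eta)\eta'_eT_e\Omega_e^{2n-2}\Big).
\end{equation}
For $\eta'=y\eta$ the integrand is $N(s-2)y\vol$. The round pair $\mathbf c_S$ is a critical
point. If $B$ is the Hessian there and $\psi=(\dot\eta,\dot A)$ is a deformation, then
\begin{equation}\label{B}
B\big(\psi,(\eta',A')\big)=\int\Lambda\big(d(\dot A+\dot\eta),\eta'\big).
\end{equation}
\end{lemma}
\begin{proof}
Integrate by parts, using $d\eta_{123}=\Omega\cdot*\eta$, $d\Omega+A\times\Omega=F\times\eta$ and
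the Bianchi identity. The Euler--Lagrange expression for $A$ is algebraic in $(\eta,\Omega)$. The
one for $\eta$ is $\Lambda(F,\cdot)$ plus an algebraic expression in $(\eta,\Omega)$.

On the sphere both are $K$-invariant, so it suffices to test them on $(\eta,0)$ and $(0,\eta)$.
The first direction gives $(2N-2N)\int\mathrm{vol}$ by homogeneity. In the second direction
$\dot F|_H=\Omega$ and $\dot\Omega=2*\eta$, which gives $(-2+2)\int\mathrm{vol}$. So the sphere is
critical.

At any point of a qc manifold, $(\eta,\Omega)$ is linearly equivalent to its value on the sphere,
where $F=-\Omega-*\eta$. This gives the formula for $d\Phi$. By invariance, $\Lambda(T,\eta)$
depends only on the component of $T|_H$ along $\Omega$, and $\Lambda(\Omega,\eta)=-2N\vol$. Along
a deformation, $(\eta,\Omega)$ stays in its linear equivalence class to first order. So we may
differentiate the formula for $d\Phi$. At $A=-\eta$ the derivative of $F+\Omega+*\eta$ is
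$d(\dot A+\dot\eta)$.
\end{proof}

For any variation $\psi$ of $\mathbf c_S$ define $\dot s(\psi)$ by
$B(\psi,(y\eta_S,0))=N\int y\,\dot s(\psi)\vol$. Let $\psi_z$ be the conformal deformation with
$\dot\eta=\frac2Nz\eta_S$. Then $\dot s(\psi_z)=-\frac1{nN}(\triangle_S+4n)z$. Vector fields and
rotations lie in the kernel of $B$. Consequently, a deformation with $\dot s=0$ is $B$-orthogonal
to all trivial deformations.

If $z$ is linear, $\psi_z$ is generated by a vector field and a rotation. So for every smooth
deformation $\psi$, the function $\dot s(\psi)$ is orthogonal to the linear functions. Hence there
is a unique $z^\sharp$ such that
\begin{equation}\label{sharpdef}
\psi^\sharp=\psi+\psi_{z^\sharp}\quad\text{satisfies}\quad\dot s(\psi^\sharp)=0,\qquad
z^\sharp(0)=0,\quad dz^\sharp(0)=0 .
\end{equation}

\subsection{Diagonalization}
Realize $\mathcal F_k$ as the polynomials of bidegree $(k+4,k)$ in $\zz\in\CC^{2n+2}$ and
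$\uu\in\CC^2$. Give it the Fock inner product, in which multiplication by a variable is adjoint to
differentiation. For a deformation $\psi$ of the sphere, possibly distributional, let $\Pi_k\psi$
be the class of its component of type $\mathcal F_k$, and let $\Pi=(\Pi_k)_{k\geq0}$.

\begin{prop}\label{diag}
The classes of $K$-finite deformations can be identified with $\bigoplus\mathcal F_k$ so that $Z$
acts as $\varpi-\varpi^*$, where $\varpi=\zz_1\uu_1+\zz_2\uu_2$, and so that for real smooth
deformations
\begin{equation}\label{Ck}
-B(\psi^\sharp,\psi')=\langle\psi,\psi'\rangle:=\sum_kC_k\,(\Pi_k\psi,\Pi_k\psi'),\qquad
C_k=\frac{(k+4)\,(k+2)!}{(k+N+3)!}.
\end{equation}
\end{prop}
\begin{proof}
\emph{Highest weight vectors.} Write a point of the sphere as a complex $(2n+2)\times2$ matrix
$\mathbf q$ whose first two rows are $(v_1,v_2)$ and $(-\bar v_2,\bar v_1)$. The form
$\sigma=v_1dv_2-v_2dv_1$ is dual to the Killing field $Y$ of a highest root of $sp(n+1,\CC)$. Put
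$\mu=\eta(Y)$, and let $X$ be the horizontal part of $Y$. Then
\[
\mu\cdot\mu=0,\qquad|\mu|^2=2|v|^4,\qquad|X|^2=2|v|^2(1-|v|^2),\qquad d\mu_i|_H=-2I_iX,
\]
\[
\varkappa:=dv_1\wedge dv_2=\varkappa^H+\sum\eta_l\wedge I_lX-\mu\cdot*\eta,\qquad
\varkappa^H\in sp(n)_\CC .
\]
Differentiating $\mu\cdot\mu=0$ gives $I_\mu X=0$. Applying the $I_a$ to this relation gives
$\mu_iI_lX-\mu_lI_iX=\sum\epsilon_{ila}\mu_aX$. Define $\psi_k$ by
\[
\dot\eta=v_1^k\mu\,\sigma,\qquad\dot A=-(k+3)\dot\eta .
\]
Since $\mu$ is quadratic in $v$, we have $d\dot\eta=(k+4)v_1^k\mu\varkappa$. The relations above
give
\[
\dot\Omega_i=d\dot\eta_i-(k+4)(\eta\times\dot\eta)_i
=(k+4)v_1^k\big(\mu_i\varkappa^H+\eta_\mu\wedge I_iX\big).
\]
The two terms are produced by variations of $\theta$ proportional to $\varkappa^HI_\mu\theta$ and
to $\eta_\mu X$. So $\psi_k$ is a deformation. It is a highest weight vector of type
$\mathcal F_k$, and
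\[
d(\dot A+\dot\eta)=-(k+2)(k+4)v_1^k\mu\varkappa .
\]

\emph{The Hessian.} For horizontal $1$-forms $a$, $b$ and $|e|=1$,
\begin{align*}
4n\,ab\,\Omega_e^{2n-1}&=g(I_ea,b)\,\Omega_e^{2n},\\
4n(2n-1)\,ab\,\Omega_l\Omega_e^{2n-2}&=\big(g(I_la,b)+(2n-2)e_l\,g(I_ea,b)\big)\Omega_e^{2n}.
\end{align*}
The second formula is the polarization of the first. In \eqref{Lam} the vertical part of $\eta'$
is paired only with $T|_H$. This pairing vanishes for $T=\mu\varkappa$, so in particular
$\dot s(\psi_k)=0$. The horizontal part of $\eta'$ is paired only with the mixed part of $T$. Take
$\eta'=\bar\mu\bar X$, and use $I_\mu X=0$ and
$g(I_\mu\bar X,I_{\bar\mu}X)=2|\mu|^2|X|^2$. The three terms of \eqref{Lam} are then
$\frac1{4n}|\mu|^2|X|^2\vol$ multiplied by
\[
\frac{2n}3,\qquad\frac43,\qquad2+\frac{4n-4}3 .
\]
Therefore
\[
B(\psi_k,\bar\psi_k)=-\frac{n+1}{2n}(k+2)(k+4)\int|v_1|^{2k}|\mu|^2|X|^2\vol .
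\]
On the sphere $|v|^2$ has the beta distribution with parameters $(2,2n)$, and $|v_1|^2/|v|^2$ is
uniform and independent of $|v|$. Thus, for a constant $c(n)>0$,
\begin{equation}\label{Bk}
B(\psi_k,\bar\psi_k)=-c(n)\frac{(k+2)(k+4)\,(k+4)!}{(k+1)\,(k+N+3)!}.
\end{equation}
In particular $\psi_k$ is non-trivial, and the embedding of Lemma~\ref{coh}~c) is onto.

\emph{The action of $Z$.} In terms of matrix units $E_{ab}$ of the appropriate sizes,
\[
Z=X_++X_-,\qquad X_+=E_{22}-\mathbf qE_{11}\mathbf q,\qquad X_-=E_{11}-\mathbf qE_{22}\mathbf q .
\]
The fields $X_\pm$ lie in the summand $\CC^{2n+2}\otimes\CC^2$ of the complexification of
$sp(n+1,1)$. We have $X_+v=-v_1v$ and $[X_+,Y]=0$, whence $X_+\psi_k=-(k+2)\psi_{k+1}$.
Identify $\zz_1^{k+4}\uu_1^k$ with a fixed multiple of $(-1)^k(k+1)!\,\psi_k$. By Schur's lemma
there are constants $b_k$ such that, on $\mathcal F_k$,
\[
X_+=\zz_1\uu_1+b_k\partial_{\zz_2}\partial_{\uu_2},\qquad
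X_-=\zz_2\uu_2+b_k\partial_{\zz_1}\partial_{\uu_1}.
\]
The coroot $[X_+,X_-]$ acts on $\psi_k$ by $2k+4$. This reads
$k(k+4)b_k-(k^2+6k+4)b_{k+1}=2k+4$, so $b_k=-1$ for all $k\geq1$.

Finally, multiply \eqref{Bk} by $(k+1)!^2$ and divide by the squared Fock norm $(k+4)!\,k!$. The
result is $-c(n)C_k$, and we absorb $c(n)$ in the identification. Both $\psi^\sharp$ and the
$\psi_k$ are $B$-orthogonal to trivial deformations, so \eqref{Ck} follows by expansion in
$K$-types.
\end{proof}

We call $\QQ(\psi)=\langle\psi,Z\psi\rangle$ the \emph{Pohozaev form}.

Under $K_0$ the space $\bigoplus\mathcal F_k$ splits into \emph{chains}, indexed by pairs of
integers $\nu\geq2$, $q\geq0$. The elements of a chain are the sums
$\sum_i\phi_i(-\varpi)^i/(\nu)_i$, where $\phi_i\in\mathcal F_q\cap\ker\varpi^*$ has degree
$\nu-2$ in $(\zz_1,\zz_2,\uu)$. The chain has $K_0$-type $S^{2q+6-\nu}\EE\otimes S^{\nu-2}\HH$, so
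different chains have different types. Put $\phi(w)=\sum\phi_iw^i$. From
$\varpi^*\varpi^i\phi_i=i(i+\nu-1)\varpi^{i-1}\phi_i$ we obtain
\begin{equation}\label{chain}
Z=(1-w^2)\partial_w-\nu w,\qquad
\langle\phi,\phi\rangle=\sum_iC_{q+i}\frac{i!}{(\nu)_i}|\phi_i|^2 .
\end{equation}
Set $y=\frac{1+w}{1-w}$ and $\hat\phi(y)=(1-w)^\nu\phi(w)$. Then $Z$ acts on $\hat\phi$ as
$2y\partial_y+\nu$.

\section{Explicit evaluation of the Pohozaev form}\label{explicit}

\subsection{Taylor coefficients as deformations of the sphere}
Let $\mathbb A_0=\{\rho\leq2\}$ and $\mathbb A_l=\{2^{l-1}\leq\rho\leq2^{l+1}\}$ for $l\geq1$.
For a function $z$, let $|z|_l$ be the $C^k$ norm of $\delta_{2^l}^*(z|_{\mathbb A_l})$. For a
variation $\psi=(\eta',A')$ of $\mathbf c_S$, define $|\psi|_l$ in the same way from
$(4^l\eta',A')$. Put
\[
\|\cdot\|^2=\sum_l2^{-2Nl}|\cdot|_l^2 .
\]
We suppress $k$. The right side of an estimate may involve a fixed number of additional
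derivatives. On $\mathbb A_l$ the rescaled integrand of $\Phi(\mathbf c_S+\psi)$ is $2^{-2Nl}$
times a polynomial with bounded coefficients in the rescaled $1$-jet of $\psi$. In particular,
$|B(\psi,\psi')|\leq C\|\psi\|\|\psi'\|$.

\begin{lemma}\label{lin}
Let $\mathcal J=U^{1/N}(\triangle_S+4n)$. If $\|z\|<\infty$, $z(0)=0$ and $dz(0)=0$, then
$\|z\|\leq C\|\mathcal Jz\|$. Consequently, $\|\psi^\sharp\|\leq C\|\psi\|$ and
$\langle\psi,\psi\rangle\leq C\|\psi\|^2$ for smooth deformations of the sphere.
\end{lemma}
\begin{proof}
Write the equation for $Uz$ and invert the flat sub-Laplacian. A source $\mathcal Jz$ of size one
on $\mathbb A_{l'}$ contributes at most $C\min(1,2^{2N(l-l')})$ to $z$ on $\mathbb A_l$. This
kernel is bounded for $\|\cdot\|$. The potential term carries an additional factor $4^{-l}$, so it
gives a compact operator. By iteration, an element of the kernel of $\mathcal J$ with finite norm
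is bounded. It therefore extends to a linear function on the sphere, which is determined by its
$1$-jet at the origin. The Fredholm alternative and interior estimates finish the proof.
\end{proof}

We identify deformations of $\eta_0$ and $\eta_S$. We write $\psi_\eps$ for the dilate of $\psi$,
given in the flat scale by $\eps^{-2}\delta_\eps^*\dot\eta$. It corresponds to
$\eps^\nu\hat\phi(\eps^2y)$.

\begin{lemma}\label{runge}
Let $j\leq N$. Every $h\in\mathcal H_j$ is a distributional deformation of the sphere.
\begin{enumerate}[a)]
\item There is a $K_0$-equivariant linear map $h\mapsto\tilde h$ into the $K$-finite deformations
such that $\tilde h-h$ has only terms of weight $>N$ at the origin.
\item $\Pi$ maps $\mathcal H_j\otimes\CC$ isomorphically onto the sum, over all chains, of the
multiples of $\hat\phi=y^c$, where $c\geq0$ is an integer with $\nu+2c=j$.
\end{enumerate}
\end{lemma}
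\begin{proof}
At distance $r$ from the point at infinity, the components of $h$ in a smooth frame are
$O(r^{-j-2})$. So is the error in the linearized equation caused by a cut-off at that distance.
Since $j+2<2N+2$, the equation holds in the sense of distributions.

Convolution over $K$, followed by truncation in $K$-types, gives $K$-finite deformations which
converge to $h$ smoothly near the origin. Their jets lie in a finite-dimensional space, so the jet
of $h$ is attained. Averaging over $K_0$ proves a). If $\Pi h=0$, the approximations are trivial.
Then $h$ is a limit of trivial polynomial deformations, and $h=0$.

Suppose now that a smooth deformation $\psi$ has a $K$-finite class lying in one chain, and that
$\psi=h+(\text{terms of weight}>j)$. Then $\eps^{-j}\psi_\eps\to h$ as distributions. Let $y^c$ be
the leading power of $\hat\phi$ at $y=0$. It follows that $\nu+2c\geq j$. Equality holds exactly
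when $h\neq0$, and then $\Pi h$ is the leading term of $\hat\phi$. Applied to $\tilde h$, this
gives one inclusion in b). For the other, take a $K$-finite class with a prescribed leading term
$y^c$, where $\nu+2c\leq N$, and remove the trivial parts of its Taylor terms of weight at most
$N$. (By \eqref{poly}, the terms of weight less than $2$ are trivial.) Apply the same observation
to the first remaining term. Such a term exists, since otherwise $\nu+2c>N$.
\end{proof}

Thus, in each chain, $\bigoplus_{j<N}\mathcal H_j$ corresponds to the sequences
$\phi_i=\frac{(\nu)_i}{i!}P(i)$, where $P$ is a polynomial with $2\deg P<N-\nu$. By
\eqref{chain} and summation by parts,
\begin{equation}\label{Qsum}
\QQ=\sum_{i\geq0}w_i\operatorname{Re}\big(P(i),P(i+1)\big),\qquad
w_i=\frac{(\nu)_{i+1}}{i!}(C_k-C_{k+1})
=\frac{(\nu)_{i+1}}{i!}\cdot\frac{(k+2)!\,\big(N(k+4)+1\big)}{(k+N+4)!},
\end{equation}
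where $k=q+i$.

\subsection{The sign of the form}
Put $\pi_i^{a,b,t}=\dfrac{(a)_i(b)_i}{i!\,(a+b+t)_i}$.

\begin{lemma}\label{hahn}
Let $a,b\geq3$, let $t\leq12$ be an integer, and let $P\neq0$ be a real polynomial with
$2\deg P<t$. Then $\sum_i\pi_i^{a,b,t}P(i)P(i+1)>0$.
\end{lemma}
\begin{proof}
The monic orthogonal polynomials $P_r(x)$, $2r<t$, are multiples of the Hahn polynomials
${}_3F_2(-r,r-t,-x;a,b;1)$. The formulas of \cite[\S9.5]{KLS} apply, because the normalized
moments are rational in the parameters. They give
\[
\frac{\|P_r\|^2}{\|P_{r-1}\|^2}
=\frac{r(a+r-1)(b+r-1)(t+a-r)(t+b-r)(t-r+1)}{(t-2r)(t-2r+1)^2(t-2r+2)},\qquad
P_r(-a)=\frac{(a)_r(t+b-r)_r}{(r-t)_r}.
\]
In the orthonormal basis the shift $P(x)\mapsto P(x+1)$ is triangular with unit diagonal. Let
$T_{rj}$, $j<r$, be its other entries. It suffices to show that the symmetric matrix with entries
$|T_{rj}|$ and zero diagonal has norm less than $2$.

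We bound the entries for $a<b$; the general case follows by symmetry and continuity. Summation by
parts shows that $P_r(x+1)-P_r(x)$ is orthogonal to the multiples of $(x+a)(x+b)$ of degree at
most $r$. So, on polynomials of degree at most $r$, the inner product with it is a combination of
the evaluations at $-a$ and $-b$. It vanishes on $P_r$ and equals $r\|P_{r-1}\|^2$ on $P_{r-1}$.
These two conditions and the formulas above yield
\[
|T_{rj}|=\gamma_{rj}\frac{2\sinh\vartheta}{b-a},\qquad
\gamma_{rj}^2=(t-2r)(t-2j)\binom tj\Big/\binom tr,
\]
\[
\vartheta=\frac12\int_a^bS(x)\,dx,\qquad
S(x)=\sum_{l=j}^{r-1}\Big(\frac1{x+l}-\frac1{x+t-l-1}\Big).
\]
For $x\geq3$ we have $S(x)\leq S(3)\big(\frac{8.5}{x+5.5}\big)^2$, and $S(3)<0.68$. With
$\kappa=\frac{8.5}{b+5.5}$ this gives $2\vartheta\leq S(3)(b-a)\kappa$ and
$\vartheta\leq3(1-\kappa)$. Hence $\sinh\vartheta/\vartheta\leq e^{\vartheta^2/6}\leq1/\kappa$, and
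\[
|T_{rj}|\leq\gamma_{rj}S(3).
\]

This bound increases with $t$ up to $t=12$. Indeed, the step from $t$ to $t+1$ increases $S(3)$,
and it multiplies $\gamma_{rj}^2$ by at least $\frac{(t+1-2r)(t+1-r)}{t(t-2r)}$. This factor is at
least $1$ unless $t=11$ and $r\in\{3,4\}$. In those cases it is at least $32/33$, while each term
of $S(3)$ is multiplied by at least $143/140$. For $t=12$ the bounds, rounded upwards, form the
matrix
\[
\mathcal T=10^{-3}\begin{pmatrix}
0&829&525&316&196&117\\ 829&0&661&525&360&225\\ 525&661&0&443&398&272\\
316&525&443&0&248&217\\ 196&360&398&248&0&96\\ 117&225&272&217&96&0\end{pmatrix}.
\]
The vector $v=(85,100,89,72,56,40)$ satisfies $\mathcal Tv<2v$ in every entry. So
$\|\mathcal T\|<2$ by the Schur test.
\end{proof}

\begin{prop}\label{sign}
For $n\leq6$ the form $\QQ$ is positive definite on $\bigoplus_{j<N}\mathcal H_j$. For $n\geq7$ it
is negative on the elements of the chain $\nu=2$, $q=0$ given by
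\[
P_*(i)=\tfrac1{12}(3i-2)(i-4)(i-10)(i-23)(i-63).
\]
\end{prop}
\begin{proof}
We have $N(k+4)+1=(N-1)(k+3)+(k+N+4)$. So $w$ is a positive combination of
$\pi^{\nu+1,q+4,N-\nu}$ and $\pi^{\nu+1,q+3,N-\nu}$. If $n\leq6$, then $N-\nu\leq12$ and
Lemma~\ref{hahn} applies.

For $N=16$, $\nu=2$ and $q=0$, the weight $w_i$ is proportional to
$(i+\frac{65}{16})\pi_i^{3,3,15}$. By Gauss's formula, the mean of $\binom ir$ with respect to
$\pi^{3,3,15}$ is $(3)_r^2\,(14-r)!/(r!\,14!)$. Expanding the polynomial
$(i+\frac{65}{16})P_*(i)P_*(i+1)$ in $\binom i0,\dots,\binom i{11}$, we find that its mean is
$-1.072\ldots\times10^7$. In \eqref{Qsum} only the term $i=0$ is negative, and
\[
\frac{w_i}{w_0}=\frac{(3)_i^2}{i!\,(N+5)_i}\Big(1+\frac{iN}{4N+1}\Big)
\]
decreases in $N$ for $i\geq1$. So the sum is negative for all $N\geq16$.
\end{proof}

For $h=h_1+\dots+h_N$ put $|h|=\sum|h_j|$ and
\[
\Theta^2=\sum_{j<N}|h_j|^2\eps^{2j}+|h_N|^2\eps^{2N}\log(1/\eps).
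\]

\begin{prop}\label{coerc}
We have $\|\tilde h_\eps\|\leq C\Theta$. If $h_N=0$, then
$\QQ(\tilde h_\eps)=\QQ(\sum\eps^jh_j)+o(\Theta^2)$ as $\eps\to0$, uniformly in $h$. If $n\leq6$,
then $\QQ(\tilde h_\eps)\geq c\Theta^2$ for all $h$ and all small $\eps$.
\end{prop}
\begin{proof}
Let $|h_j|=1$. Then $|\tilde h_{j,\eps}-\eps^jh_j|_l\leq C(2^l\eps)^{N+1}$ for $2^l\eps\leq1$. For
$2^l\eps\geq1$, smoothness at infinity gives $|\tilde h_{j,\eps}|_l\leq C2^l\eps$. This proves the
first claim. It also shows that, for $j<N$, the deformations $\eps^{-j}\tilde h_{j,\eps}$ and
their $Z$-derivatives converge in the norm $\|\cdot\|$. By Lemma~\ref{lin} they converge in the
Hilbert space defined by $\langle\cdot,\cdot\rangle$, which proves the second claim.

For $j=N$, divide instead by $\eps^N\sqrt{\log(1/\eps)}$. The resulting family and its
$Z$-derivative are bounded, and they tend to zero in each $K$-type. So they tend to zero weakly,
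and the mixed terms are $o(\Theta^2)$. Since $(Z-N)\tilde h_N$ has no terms of weight at most $N$,
\[
\QQ(\tilde h_{N,\eps})=N\langle\tilde h_{N,\eps},\tilde h_{N,\eps}\rangle
+O\big(\eps^{2N}\sqrt{\log(1/\eps)}\big).
\]
The weights in \eqref{chain} are comparable with $(1+i)^{1-\nu-N}$. So $\langle\phi,\phi\rangle$
is comparable with the integral of $|\phi|^2(1-|w|^2)^{N+\nu-2}$ over the unit disc. Consider the
sector $1\leq|y|\leq C^{-1}\eps^{-2}$, $|\arg y|\leq\pi/4$. By Lemma~\ref{runge}, the integrand
for $\tilde h_{N,\eps}$ is comparable there with $\eps^{2N}|1-w|^{-2}$. The integral is therefore
at least $c\,\eps^{2N}\log(1/\eps)$. Together with Proposition~\ref{sign}, this proves the last
claim.
\end{proof}

\section{The asymptotic Pohozaev identity and the proof of Theorem~\ref{main}}

\subsection{The expansion}
Consider qc structures in normal form on $\{\rho\leq1\}$, in a $C^\infty$-compact family. Let
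$\eps\ll r\leq\delta$, where $\delta$ is small. Suppose that $u^{2/N}\eta$ has
$s=2+\tau f\circ\delta_{1/\eps}$ for a constant $\tau$ with $|\tau|\leq\delta$. The case
$\tau\neq0$ is needed only in Section~\ref{high}. Write
\[
\eps^Nu\circ\delta_\eps=U(1+z),
\]
and assume that $z(0)=0$, $dz(0)=0$, and $|z|\leq\delta$ for $\eps\rho\leq32r$. Let $\chi$ be a
fixed cut-off function of $\eps\rho/r$, equal to $1$ for $\eps\rho\leq r$ and to $0$ for
$\eps\rho\geq2r$. Put
\[
\ell=-\frac1n\int_{r\leq\eps\rho\leq2r}f\,(\triangle_S+4n)(\chi z)\vol,\qquad
E=\sqrt r+r^{-N}\Big(|h|+\sup_{r/32\leq\eps\rho\leq32r}|z|\Big),
\]
and $\Xi=\delta\Theta+|\tau|+E\eps^N$.

\begin{prop}\label{poh}
There is $\gamma\in[C^{-1},C]$ such that
$\big|\gamma\tau+\ell-\QQ(\tilde h_\eps)\big|\leq C(\Theta+\Xi)\,\Xi$. The constant $C$ does not
depend on $\eps$, $r$ or $\delta$.
\end{prop}
\begin{proof}
Let $\mathbf c_S+\psi$ be the pair of the qc structure $\delta_\eps^*(u^{2/N}\eta)$, and put
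\[
H_l=\sum_{j\leq N}|h_j|(2^l\eps)^j+(2^l\eps)^{N+1}.
\]
On the annuli which meet the support of $\chi$ we have $H_l\leq C\delta$. Interior estimates bound
every $C^k$ norm $|z|_l$ by $C(H_l+|\tau|+\sup|z|)$, with the supremum taken over the adjacent
annuli. This justifies the losses of derivatives below. The equation and Lemma~\ref{nf} give
\[
|\mathcal Jz|_l\leq C(H_l+\delta|z|_l+|\tau|),\qquad
|\psi-\psi_z-\tilde h_\eps|_l\leq C\big(\delta H_l+\delta|z|_l+(2^l\eps)^{N+1}\big).
\]
The terms with derivatives of $\chi$, and also $(1-\chi)\tilde h_\eps$, have norm at most
$C(E\eps^N+|\tau|)$. Apply Lemma~\ref{lin} to $\chi z$ and absorb the term $\delta\|\chi z\|$.
This gives $\|\chi z\|\leq C(\Theta+\Xi)$. Hence $\hat\psi=\chi\psi$ satisfies
\[
\sup_l|\hat\psi|_l\leq C\delta,\qquad\|\hat\psi\|\leq C(\Theta+\Xi),\qquad
\|\hat\psi-\psi_{\chi z}-\tilde h_\eps\|\leq C\Xi .
\]
Where $\chi=1$, the pair $\mathbf c=\mathbf c_S+\hat\psi$ is a qc structure with $s=2+\tau f$. By
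Lemma~\ref{first}, $|U^{1/N}\dot s(\hat\psi)|_l\leq C(|\hat\psi|_l^2+|\tau|)$ there. So
$\|U^{1/N}\dot s(\hat\psi)\|\leq C\Xi$. Let $z^\sharp$ correspond to $\tilde h_\eps$ as in
\eqref{sharpdef}. Lemma~\ref{lin}, applied to $\chi z-z^\sharp$, now yields
\begin{equation}\label{close}
\|\hat\psi-\tilde h_\eps^\sharp\|\leq C\Xi .
\end{equation}

By invariance under diffeomorphisms, the Euler--Lagrange expression of $\mathbf c$ paired with
$\mathcal L_Z\mathbf c$ is the differential of a local expression in $\mathbf c$. Its integral
vanishes, because $\mathbf c=\mathbf c_S$ near infinity. Write $\hat\psi=(\eta',A')$ and
$\mathcal L_Z\mathbf c_S=(f\eta_S,A_f)$, and put $Z\hat\psi=\mathcal L_Z\hat\psi-(f\eta',0)$. We
obtain the Pohozaev identity
\[
d\Phi_{\mathbf c}\big(f(\eta_S+\eta'),A_f\big)+d\Phi_{\mathbf c}(Z\hat\psi)=0 .
\]
The second term is $B(\hat\psi,Z\hat\psi)+O(\delta\|\hat\psi\|^2)$. By \eqref{close}, \eqref{B}
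and \eqref{Ck}, it equals $-\QQ(\tilde h_\eps)+O((\Theta+\Xi)\Xi)$.

In the first term, the region $\eps\rho\leq r$ contributes $N\tau\int f^2\vol=\gamma\tau$. The
region $r\leq\eps\rho\leq2r$ contributes a $K_0$-invariant linear functional of $\psi$, of size
$(\eps/r)^{2N}$, plus $O(\Xi^2)$. In that region
\[
\psi=\psi_z+\sum_{j\leq2N}\eps^jh_j+O\big(r^{2N+1}+(H_l+|z|_l)^2\big).
\]
The $h_j$ do not contribute, by \eqref{noinv}, and the remainder contributes $O(\Xi^2)$. Finally,
$\chi\psi_z-\psi_{\chi z}$ is supported in that region, and $\mathcal L_Z\mathbf c_S$ lies in the
kernel of $B$. So $\psi_z$ contributes the integral of $Nf\dot s(\psi_{\chi z})$ over the region,
which is $\ell$.
\end{proof}

From now on we omit the indices of sequences and pass freely to subsequences.

\begin{prop}\label{local}
Let $n\leq6$. Consider a smoothly convergent sequence of normal forms on $\{\rho\leq1\}$, and
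solutions of \eqref{Y} with $u(0)=\eps^{-N}\to\infty$, $du(0)=0$ and $u\leq CU_\eps$. Then the
limit structure has $h_1=\dots=h_N=0$. Moreover, $\eps^{-N}u$ converges on the punctured ball to a
function $G$ as in \eqref{G} with $m(G)\leq0$.
\end{prop}
\begin{proof}
By Theorem~\ref{Liou}, $z\to0$ locally on $\GG$. By dominated convergence, $\eps^{-N}Lu$ tends to
the same multiple of the Dirac mass as the flat operator applied to $\rho^{-2N}$. So
$\eps^{-N}u\to G$ with $\rho^{2N}G\to1$ at the origin. The same argument applies after rescaling
by any $\sigma\to0$ with $\sigma/\eps\to\infty$. The limit is then a fundamental solution on $\GG$
bounded by $C\rho^{-2N}$, so it equals $\rho^{-2N}$. It follows that, for a given $\delta$, the
hypotheses of Proposition~\ref{poh} hold for all small $r$ and all late terms of the sequence.

Fix a small $\delta$. Propositions~\ref{coerc} and \ref{poh}, with $\tau=0$, give
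\[
c\,\Theta^2\leq\ell+CE^2\eps^{2N}.
\]
For fixed $r$ the right side is $O(\eps^{2N})$. Hence $|h|\to0$, and by \eqref{G} we get
$\limsup E\leq C\sqrt r$.

In the original coordinates, $\eps^{-2}\eta_S\to\rho^{-4}\eta_0$ and $f\to-2$ on
$\{r\leq\rho\leq2r\}$. By conformal covariance and \eqref{mass},
\[
\eps^{-2N}\ell\longrightarrow\frac2n\int_{r\leq\rho\leq2r}\rho^{-2N}
\triangle_0\big(\chi\,(\bar G-\rho^{-2N})\big)\vol_0=-c'm+O(\sqrt r),\qquad c'>0 .
\]
Letting $r\to0$, we obtain $m\leq0$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Assume that $\max u\to\infty$. We select concentration points as in \cite{DH}. Start with a
maximum point of $u$. As long as possible, add to the set $S$ of chosen points the highest
critical point $x$ with $\operatorname{dist}(x,S)^Nu(x)\geq1$. Here $\operatorname{dist}$ is the
Carnot--Carath\'eodory distance. The resulting finite set satisfies
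\begin{equation}\label{sel}
\operatorname{dist}(p,p')^Nu(p)\geq1\quad(p\neq p'\in S),\qquad
\operatorname{dist}(x,S)^Nu(x)\leq C\quad(x\in M).
\end{equation}
Indeed, if the second bound fails, rescale at a point where its left side is largest. By
Theorem~\ref{Liou} the limit has a non-degenerate maximum. This gives a critical point of $u$
which could have been added to $S$.

Let $\sigma$ be the least distance between points of $S$, and let $\sigma=1$ if $S$ is a single
point. If $\sigma\to0$, replace $(\eta,u)$ by $(\sigma^{-2}\eta,\sigma^Nu)$ and centre at a closest
pair. The spaces then converge to $X=\GG$. Otherwise put $X=M$. In both cases the sets $S$
converge to a locally finite set $S_\infty$, which has at least two points if $X=\GG$. By
\eqref{sel}, the Harnack inequality holds uniformly on compact subsets of $X\setminus S_\infty$.

The sequence is unbounded near some point of $S_\infty$. For $X=M$ this is our assumption. For
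$X=\GG$, a locally bounded sequence would converge to an entire solution with two critical points,
contrary to Theorem~\ref{Liou}.

Let $p\in S$ converge to such a point. Rescaling at the maximum of $u$ near $p$, and using
\eqref{sel}, shows that $u\leq Cu(p)$ near $p$. Pass to the normal form at $p$ and put
$u(p)=\eps^{-N}$. Then $\eps^Nu\circ\delta_\eps\to U$.

We claim that $u\leq2U_\eps$ on a ball of fixed radius. If not, the largest radius $r'$ with this
property satisfies $r'\to0$ and $r'/\eps\to\infty$. Rescale by $r'$ and apply
Proposition~\ref{local}. By the Harnack inequality, $G$ extends to a positive harmonic function on
$\GG\setminus0$. Then $G-\rho^{-2N}$ is an entire harmonic function which is bounded below, so it
is constant. The constant is $1$, because $G=2$ at some point with $\rho=1$. This contradicts
$m(G)\leq0$ and proves the claim.

Thus Proposition~\ref{local} applies at $p$, and $u$ is comparable with $\eps^N$ on compact
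subsets of $X\setminus S_\infty$. If $u$ were bounded near another point of $S_\infty$, the Harnack
inequality would give $u\to0$ there, contrary to \eqref{sel}. So the proposition applies at every
point of $S_\infty$, with comparable values of $\eps$. Hence $\eps^{-N}u\to G>0$, where $LG$ is a
sum of positive point masses at all the points of $S_\infty$, and $m(G)\leq0$ at the limit of $p$.

If $X=\GG$, then $G-\rho^{-2N}$ is superharmonic, has a pole, and has non-negative lower limit at
infinity. It is therefore positive at the origin, which is a contradiction. So $X=M$. By
\eqref{sel} every blow-up point lies in $S_\infty$, and there $W^{qc}=O(\rho^{2n+1})$. This proves
a).

Under the hypotheses of b), $G$ is the normalized Green function at the limit of $p$ plus a
non-negative combination of other Green functions. Theorem~\ref{pmt} gives $m(G)>0$, which is again
a contradiction. So $u$ is bounded. Since $L\geq c>0$, integrating $uLu$ gives a positive lower
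bound for $\max u$. The Harnack inequality and interior estimates complete the proof. \qed

\section{Blow-up in dimensions at least thirty-one}\label{high}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $n\geq7$, so that $N\geq16$. Let $\Gamma\subset Sp(1)\subset K_0$ be the quaternion group of
order eight. It fixes no non-zero tangent vector at the origin, and the $\Gamma$-invariant linear
functions on the sphere are the multiples of $f$.

\emph{Step 1. A family of qc structures.} We use LeBrun's construction \cite{LeB}. The classes in
Lemma~\ref{coh}~c) are represented, for the covering by $\{\uu_1\neq0\}$ and $\{\uu_2\neq0\}$, by
sums of Laurent polynomials $Q(\zz)\uu_1^{-a}\uu_2^{-b}$ of total degree $2$ with $a,b\geq1$.
Reglue the two charts by the Hamiltonian flow of a small real class. This gives the twistor space
of a complete quaternionic K\"ahler deformation of the hyperbolic metric. Its conformal infinity is
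a qc structure on the sphere \cite{LeB,Biq1,D}, which depends smoothly on the class in any
finite-dimensional space of classes.

The derivative of this family is a non-zero multiple of the given class. Indeed, $\lambda$ is the
pull-back of the Liouville form under the parametrized twistor lines. If $Y_1$ and $Y_2$ are the
variations of these lines in the two charts, then $\beta=\bar\partial(\lambda(Y_a))$, and
$\lambda(Y_1)-\lambda(Y_2)$ is a constant multiple of the Hamiltonian. The group $\Gamma$ permutes
the two charts, so invariant classes give invariant structures.

By Lemma~\ref{runge}~a), we can choose the space of invariant classes so that the map to the
normal form coefficients $h\in\bigoplus_{j\leq N}\mathcal H_j^\Gamma$ is a submersion at $0$. Take
a local section, and extend the normalizing transformations equivariantly by cut-offs. We obtain a
smooth family $\eta^h$ of $\Gamma$-invariant qc structures on the sphere, with $\eta^0$ standard,
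such that $U^{-2/N}\eta^h$ is in normal form at the origin with coefficients $h$. By invariance,
the horizontal space at infinity is the standard one. So, in the scale-invariant sense,
$U^{-2/N}\eta^h$ differs from $\eta_0$ by at most
\[
C\min\Big(|h|,\ \sum_{j\leq N}|h_j|\rho^j+|h|\rho^{N+1}\Big).
\]

The chain $\nu=2$, $q=0$ has type $S^4\EE$, so it is fixed by $\Gamma$. Join $P_*$ to $(i+1)^5$ by
a segment with parameter $\sigma\in[0,1]$, and multiply by a fixed real vector of $S^4\EE$. By
Lemma~\ref{runge}~b) this defines
\[
h^\sigma=h_2^\sigma+h_4^\sigma+\dots+h^\sigma_{12},\qquad h_{12}^\sigma\neq0 .
\]
By Proposition~\ref{sign} and \eqref{Qsum}, $\QQ(h^0)<0<\QQ(h^1)$. For a small fixed $\kappa>0$
take $h_j=\kappa\eps^{12-j}h_j^\sigma$. Then $\Theta$ is comparable with $\kappa\eps^{12}$. The
structure $\eps^{-2}\delta_\eps^*(U^{-2/N}\eta^h)$ differs from $\eta_0$ by at most
$C\kappa\min(1,\eps^{12}(1+\rho)^{12})$. Let $L^\eps$ be its Yamabe operator.

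\emph{Step 2. Reduction to one equation.} We solve
\begin{equation}\label{LS}
L^\eps\big(U(1+z)\big)=(2+\tau f)\big(U(1+z)\big)_+^{1+2/N},\qquad z(0)=0,
\end{equation}
for $\tau\in\mathbb R$ and a $\Gamma$-invariant function $z$, in the norm
$\sup(1+\rho)^{-12}|z|$.

For $0<a<2N$, the flat potential of $U^{(a+2)/(2N)}$ is comparable with $(1+\rho)^{-a}$, and it is
a strict supersolution for $L^\eps$ when $\kappa$ is small. So $L^\eps$ satisfies the maximum
principle, and it has a uniformly bounded inverse from functions $O((1+\rho)^{10-2N})$ to
functions $O((1+\rho)^{12-2N})$. The linearization of \eqref{LS} at $(z,\tau)=(0,0)$ is a compact
perturbation of this isomorphism, so it has index zero.

Its inverse is bounded uniformly in $\eps$ and $\sigma$ for small $\kappa$. Otherwise a limit as
$\kappa\to0$ would be a non-zero solution of $(\triangle_S+4n)z=-nN\tau f$ with $z(0)=0$. The
singularity of $z$ at infinity is removable. Integration against $f$ gives $\tau=0$. Then $z$ is a
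multiple of $f$, so $z=0$.

The error term in \eqref{LS} has norm $O(\kappa\eps^{12})$. Since $24/N<2$, the nonlinear terms
have a small Lipschitz constant on small balls. The contraction principle gives a solution,
continuous in $\sigma$, with
\[
|\tau|\leq C\kappa\eps^{12},\qquad|z|\leq C\kappa\eps^{12}(1+\rho)^{12}.
\]
By the maximum principle $1+z>0$, and by invariance $dz(0)=0$.

\emph{Step 3. Conclusion.} Fix $r=\delta$ small, and then $\kappa$ small. Proposition~\ref{poh}
applies with $E$ bounded, $\ell=O(\eps^{2N})$ and $\eps^N=o(\Theta)$. Together with
Proposition~\ref{coerc}, it gives
\[
(\gamma+o(1))\,\tau=\kappa^2\eps^{24}\big(\QQ(h^\sigma)+O(\delta)+o(1)\big).
\]
So for every small $\eps$ there is a $\sigma$ with $\tau=0$. The corresponding solution of
\eqref{Y} for $\eta^h$ is $O(\operatorname{dist}^{-12})$ at the point at infinity. Since $12<N$,
this singularity is removable. We obtain a smooth positive solution on the sphere with
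$u(0)=\eps^{-N}$.

Along a sequence $\eps\to0$, the structures converge to $\eta^h$ with
$h=\kappa h_{12}^\sigma\neq0$. Suppose that this limit is spherical near the origin. Then a change
of coordinates, frame and scale takes the flat structure to its normal form. After composing with
an automorphism of $\GG$, we may assume that this change is the identity in weight zero. Its lowest
term of weight less than $12$ is then an infinitesimal automorphism of $\GG$, and composing with
the flow removes that term. After finitely many steps we find that $h_{12}^\sigma$ is trivial, a
contradiction.
\end{proof}

\end{document}
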